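\documentclass[letterpaper,11pt]{amsart}

\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}

\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\A{{\mathbb A}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cT{\mathcal{T}}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}
\def\cZ{\mathcal{Z}}
\def\fb{\mathfrak{b}}
\def\fS{\mathfrak{S}}
\def\sing{\mathrm{sing}}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator{\ind}{ind}
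\DeclareMathOperator{\coker}{coker}

\begin{document}

\title{A Castelnuovo criterion for the Nash problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the image of the Nash map, in every dimension, in terms of rational curves. A divisor over the singular locus of a complex variety is missed by the Nash map if and only if, on every sufficiently high log resolution, it is swept out by logarithmic $(-1)$-curves. These are trees of rational curves, endowed with a log structure, that have index one and globally generated normal sheaf. The criterion gives a converse to the construction by which Ishii and Koll\'ar found the first counter-examples to the Nash problem. We also show that lying in the image of the Nash map is a Zariski open condition in families.
\end{abstract}

\maketitle

\section{Introduction}

Nash \cite{Na} attached a divisorial valuation to each irreducible family of arcs through the singular locus of a complex variety, and asked which valuations are obtained. For surfaces the answer, due to Fern\'andez de Bobadilla and Pe Pereira \cite{FP}, can be read off from Castelnuovo's contractibility criterion: one gets the exceptional curves that do not become $(-1)$-curves on any resolution. Nash's candidate in higher dimensions was the set of essential valuations. This set is too large, as was shown by Ishii and Koll\'ar \cite{IK} in dimensions $\ge 4$ and by de Fernex \cite{dF} in dimension 3. Since then the problem has been to find a geometric description of the valuations that do occur (see the survey \cite{dF2}).

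This paper gives such a description for all complex varieties. A divisor $E$ fails to come from a family of arcs exactly when, on sufficiently high log resolutions, it is swept out by \emph{logarithmic $(-1)$-curves}. The simplest of these curves are the fibers of a blow-up of a smooth codimension two center inside an exceptional divisor. In general they are trees of rational curves, which may leave $E$, and several of them may pass through a general point of $E$. For this reason they need not define a contraction of $E$, and $E$ can still be essential.

Ishii and Koll\'ar exclude a divisor by finding in it lines whose normal bundles have no first cohomology. Our result says that this obstruction, once extended to log trees, is the only one. The criterion refers to a model that is produced by toroidalization. It is not a numerical test on an arbitrary resolution, although it implies a numerical necessary condition.

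Our second result concerns families. The second example of \cite{dF} is obtained by degenerating the first, and it requires a computation with jet schemes because no suitable semicontinuity statement for arc spaces was available. We prove in general that a divisor missed by the Nash map is still missed after specialization.

Sections~\ref{s:nash} and~\ref{s:log} contain the definitions, and the results are stated in Section~\ref{s:results}. The criterion is proved in Sections~\ref{s:smoothing}--\ref{s:converse}, and the statement on families in Section~\ref{s:families}. The last section returns to the known counter-examples. Varieties are defined over $\C$, and $k$ always denotes an algebraically closed field containing $\C$.

\section{The Nash problem}
\label{s:nash}

Let $X$ be a variety of dimension $n$, let $J_\infty(X)$ be its arc scheme, and let $\pi_X\colon J_\infty(X)\to X$ be the projection. We fix a proper closed subset $Z\subset X$. The classical case is $Z=X_\sing$.

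Let $E$ be a prime divisor on a resolution $f\colon Y\to X$, with $f(E)\subset Z$. We denote by $\cA_E\subset J_\infty(X)$ the closure of the image of $\pi_Y^{-1}(E)$. It is an irreducible subset of $\pi_X^{-1}(Z)$, and it depends only on the valuation $\val_E$. Its generic point is the \emph{generic arc} of $E$. This arc lifts to an arc on $Y$ that is transverse to $E$ at the generic point of $E$, so the order of vanishing along it is $\val_E$.

We say that $\val_E$ is a \emph{Nash valuation} if $\cA_E$ is an irreducible component of $\pi_X^{-1}(Z)$. When $Z=X_\sing$, the Nash valuations form the image of the Nash map \cite{Na,IK}.

A \emph{wedge} is a morphism $\Phi\colon\Spec k[[s,t]]\to X$. Its \emph{special arc} is obtained by setting $s=0$, and its \emph{general arc} is the induced map $\Spec k((s))[[t]]\to X$. The special arc is a specialization of the general arc. We use the following case of Reguera's Curve Selection Lemma.

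\begin{thm}[{\cite[Corollary~4.8]{Re}}]
\label{t:CSL}
If $\val_E$ is not a Nash valuation, then there is a wedge whose special arc is the generic arc of $E$ and whose general arc lies in $\pi_X^{-1}(Z)\smallsetminus\cA_E$.
\end{thm}

\section{The logarithmic setting}
\label{s:log}

A \emph{log model} is a projective birational morphism $f\colon Y\to X$ from a smooth variety, together with a simple normal crossing divisor $\Sigma=\sum\Sigma_i$ containing $\Ex(f)$, such that $f^{-1}(Z)$ is a union of components of $\Sigma$. We always assume that $E$ is one of the $\Sigma_i$. A log model $(Y',\Sigma')$ \emph{dominates} $(Y,\Sigma)$ if there is an $X$-morphism $Y'\to Y$ and $\Sigma'$ contains the inverse image of $\Sigma$. A property holds on every \emph{sufficiently high} log model if it holds on all those that dominate a fixed one. We write $Y^\dagger$ for $Y$ with the log structure defined by $\Sigma$ (see \cite{KK}).

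Let $k^\dagger$ be the standard log point, whose log structure is generated by an element $s$. A \emph{log curve} $\Gamma^\dagger$ over $k^\dagger$ is a fine and saturated log smooth scheme over $k^\dagger$ whose underlying scheme $\Gamma$ is a reduced curve. By \cite{KF}, $\Gamma$ is a nodal curve with marked points. At a node the log structure is generated by $s$ and the two branch coordinates, with a relation $xy=s^\ell$. At a marked point it is generated by $s$ and a local coordinate $w$, and elsewhere by $s$ alone. Log smooth deformations have the same local description.

We consider log curves of the form
\[
\Gamma=\Delta\cup C,
\]
where $C$ is a proper connected curve of arithmetic genus zero, $\Delta$ is a smooth affine curve meeting $C$ in a single node $o$, and the marked points $p_1,\dots,p_r$ lie on $C$. Let $C^\dagger$ be $C$ with the induced log structure.

Under a morphism $g\colon C^\dagger\to Y^\dagger$, a local equation of $\Sigma_i$ pulls back at $p_j$ to $s^aw^{m_{ij}}$ times a unit. The integers $m_{ij}\ge0$ are the \emph{contact orders} at $p_j$. They are the weights of a monomial valuation $u_j$, centered on the component of $\bigcap_{m_{ij}>0}\Sigma_i$ through $g(p_j)$.

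\begin{defn}
A \emph{log tree sweeping out $E$} is a morphism $g\colon C^\dagger\to Y^\dagger$ over $\C$ with the following properties.
\begin{enumerate}
\item The map $f\circ g$ contracts $C$, and $g(o)$ is the generic point of $E$.
\item At $o$, a local equation of $E$ pulls back to the coordinate of the branch $\Delta$, up to a unit.
\item The valuations $u_j$ are nontrivial, and one of them has center in $Z$ and is different from $\val_E$.
\end{enumerate}
\end{defn}

Log trees are punctured maps in the sense of \cite{ACGS}, but we do not use that theory. The degree of $g^*\cO_Y(\Sigma_i)$ on a component of $C$ is the sum of the signed contact orders at its special points. These cancel at the nodes of $C$, so
\begin{equation}
\label{eq:degree}
\Sigma_i\cdot C=\sum_j m_{ij}-\ord_E(\Sigma_i).
\end{equation}

The log tangent sheaf of $C^\dagger$ is $\cT=\omega_C(o+\sum p_j)^{-1}$. We define the \emph{normal sheaf} and the \emph{index} of $g$ by
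\[
\cN_g=\coker\big(dg\colon\cT\to g^*T_Y(-\log\Sigma)\big),
\]
\[
\ind(g)=\deg g^*T_Y(-\log\Sigma)-\deg\cT=-(K_Y+\Sigma)\cdot C+r-1.
\]
The tree is \emph{unobstructed} if $H^1(C,\cN_g)=0$, and \emph{free} if $\cN_g$ is globally generated. A free tree is unobstructed, because $H^1(C,\cO_C)=0$. A \emph{logarithmic $(-1)$-curve} is a free log tree of index one.

\begin{eg}
\label{eg:line}
Let $L\subset E_k$ be a smooth rational curve through a point $o$ lying over the generic point of $E$. Suppose that $L$ is contracted by $f$ and that $E\cdot L=-1$. Suppose also that $L$ is transverse to $\Sigma-E$ and meets another component of $f^{-1}(Z)$. Identify $L$ with the exceptional curve of the blow-up of the $(s,t)$-plane at the origin, with $\Delta$ the proper transform of $\{s=0\}$, and mark the points of $L\cap(\Sigma-E)$. An isomorphism between $\cO_Y(E)|_L$ and the normal bundle of the exceptional curve turns $L$ into a log tree. The residue sequence of $T_Y(-\log\Sigma)|_E$ gives
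\[
0\to\cO_L(1)\to\cN_g\to\cN_{L/E}\to0.
\]
Thus the tree is unobstructed if and only if $H^1(L,\cN_{L/E})=0$, and it is a logarithmic $(-1)$-curve if and only if $\cN_{L/E}$ is trivial.
\end{eg}

Index one is the smallest possible value.

\begin{lem}
\label{l:positive}
Every free log tree has index at least one.
\end{lem}

\begin{proof}
The index is the sum, over the components $D$ of $C$, of the numbers
\[
\iota_D=\deg g^*T_Y(-\log\Sigma)|_D-\deg\cT|_D.
\]
Call $D$ \emph{idle} if $dg$ vanishes on it. An idle component is contracted by $g$ and contains neither $o$ nor a marked point, so $\iota_D$ is the number of its nodes minus 2. If $D$ is not idle, then $\iota_D$ is the number of zeros of $dg|_D$ plus the degree $\delta_D$ of the torsion free quotient of $\cN_g|_D$. By freeness, $\delta_D\ge0$.

Consider a connected component of the union of the idle components, and let $e\ge1$ be the number of nodes in which it meets the rest of $C$. It contributes $e-2$ to the index, and these $e$ nodes are zeros of $dg$ on the adjacent components. Hence $\ind(g)\ge0$. If equality holds, then $e=1$ in every case, $dg$ has no further zeros, and all the $\delta_D$ vanish. Assume that this is so.

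The map $g$ is not constant, since otherwise \eqref{eq:degree} would give $r=1$ and $u_1=\val_E$. Choose a component $D$ that is not contracted by $g$ and is as close as possible to $o$. Let $o'$ be the special point of $D$ nearest to $o$. Then $g(o')=g(o)$, and $g(D)\subset E$ because $g(C)\subset\Sigma$. We have $dg(o')\ne0$, for otherwise the idle locus would separate $D$ from $o$, giving $e\ge2$.

Let $\theta=z\,\partial/\partial z$ be the canonical section of $T_Y(-\log\Sigma)|_E$, where $z$ is a local equation of $E$. It spans the kernel of $T_Y(-\log\Sigma)\to T_Y$ at $g(o')$, so it spans the image of $dg(o')$. Therefore $\theta$ induces a section of the torsion free quotient of $\cN_g|_D$ that vanishes at $o'$. This section is not zero, since $g|_D$ is not constant. Thus $\delta_D>0$, a contradiction.
\end{proof}

\section{Earlier results and the criterion}
\label{s:results}

Two general sufficient conditions for a valuation to be Nash involve rational curves. Lejeune-Jalabert and Reguera \cite{LJR} showed that exceptional divisors over the singular locus that are not uniruled give Nash valuations. De Fernex and Docampo \cite{dFD} showed the same for the exceptional divisors on a relative minimal model. Both arguments resolve the indeterminacy of a wedge and study the rational curves that appear, and this is also our starting point. Complete descriptions are known for special classes, such as toric varieties \cite{IK} and $cA$-type singularities \cite{JK}.

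In the opposite direction, \cite[Lemma~4.2]{IK} constructs wedges from lines $L\subset E$ with $H^1(L,\cN_{L/E})=0$, when $E$ is extracted by blowing up a hypersurface singularity. De Fernex \cite[Section~7]{dF} proposed to build such wedges on the resolution, in a formal neighborhood of the line, and then to contract the line. We carry this out for log trees and prove a converse.

\begin{thm}
\label{t:main}
Let $X$ be a complex variety, $Z\subset X$ a proper closed subset, and $E$ a prime divisor over $X$ with center in $Z$. The following are equivalent.
\begin{enumerate}
\item[(a)] The valuation $\val_E$ is not a Nash valuation.
\item[(b)] On some log model, $E$ is swept out by an unobstructed log tree.
\item[(c)] On every sufficiently high log model, $E$ is swept out by a logarithmic $(-1)$-curve.
\end{enumerate}
\end{thm}

Clearly (c) implies (b). That (b) implies (a) is a matter of deformation theory. To go from (a) to (c), we first use Krull's principal ideal theorem to find a wedge along which the generic arc of $E$ splits in codimension one. We then toroidalize an algebraic family of such wedges, which removes the obstructions.

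The second theorem concerns the following situation. Let $T$ be a variety and let $f\colon\cY\to\cX$ be a morphism of varieties over $T$. Assume that the fibers $X_\lambda$ and $Y_\lambda$ are varieties, that $\cY$ is smooth over $T$, and that $f$ is an isomorphism over an open set meeting every $X_\lambda$. Let $\cZ\subset\cX$ be a closed subset containing no fiber. Let $\cE\subset f^{-1}(\cZ)$ be a divisor that is smooth over $T$ with irreducible fibers $E_\lambda$. We do not require $f$ to be proper.

\begin{thm}
\label{t:open}
The set of $\lambda\in T$ such that $\val_{E_\lambda}$ is a Nash valuation for $(X_\lambda,Z_\lambda)$ is Zariski open.
\end{thm}

In particular, the number of Nash components is lower semicontinuous in a family with a simultaneous log resolution of $(\cX,\cZ)$.

\section{From trees to wedges}
\label{s:smoothing}

\begin{prop}
If $E$ is swept out by an unobstructed log tree, then $\val_E$ is not a Nash valuation.
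\end{prop}

\begin{proof}
We may assume that $X$ is affine. Let $g\colon C^\dagger\to Y^\dagger$ be the tree, and suppose that $u_1$ has center in $Z$ and differs from $\val_E$. Let $\cB\subset\pi_X^{-1}(Z)$ be the closure of the image of the set of arcs on $Y$ with contact order $m_{i1}$ along each $\Sigma_i$. It has finitely many irreducible components, and their generic points define monomial valuations different from $\val_E$. It is therefore enough to show that $\cA_E\subset\cB$.

Let $\alpha\colon\Delta\to Y_k$ be any map from a smooth affine curve that meets $\Sigma$ only at one point $o\in\Delta$, is transverse to $E$ there, and has $\alpha(o)=g(o)$. The arcs defined by such maps are dense in $\cA_E$, because they realize every transverse jet through $g(o)$. We show that each of them lies in $\cB$.

Glue this curve $\Delta$ to $C$ at $o$, and call the result $\Gamma$. If $z$ is a local equation of $E$, then $C^\dagger$ has a chart $xy=s^\ell$ at $o$ with $x=g^*z$. Extend the chart by setting $x=\alpha^*z$ and $y=0$ on $\Delta$. Then $\Gamma$ is a log curve, and $g$ and $\alpha$ glue to a morphism $G\colon\Gamma^\dagger\to Y^\dagger$. The kernel of $\coker(dG)\to\cN_g$ is supported on the affine curve $\Delta$, so $H^1(\Gamma,\coker(dG))=0$. Since $\Gamma$ is a curve, the map
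\begin{equation}
\label{eq:surj}
H^1(\Gamma,T_{\Gamma^\dagger})\to H^1\big(\Gamma,G^*T_Y(-\log\Sigma)\big)
\end{equation}
is surjective.

Suppose that $(\Gamma^\dagger,G)$ has been extended over $k[s]/(s^m)$, with the log structure generated by $s$. By \cite[(3.9), (3.14)]{KK}, the curve extends to the next order, and its extensions form a torsor under the source of \eqref{eq:surj}. The obstruction to extending the map lies in the target of \eqref{eq:surj}, and changing the extension of the curve changes it through \eqref{eq:surj}. Hence the obstruction can be made zero. In the limit we obtain a formal log curve $\fS$ over $k[[s]]$ and a log morphism $\fS\to Y^\dagger$.

We now contract $C$. Consider the path in the dual graph from $\Delta$ to the marked point $p_1$. The piecewise linear function that is zero on $\Delta$, has slope one along this path, and has slope zero elsewhere, is a section of the characteristic monoid of $\fS$. It defines a line bundle $\cL$ with a map $\cL\to\cO_\fS$. A local generator maps to the coordinate of the branch $\Delta$ at $o$, and to $s^cw$ at $p_1$, for some $c$. The bundle $\cL$ has degree zero on every component of $C$ and is trivial on $\Delta$. Since $C$ is a tree and $H^1(\Gamma,\cO_\Gamma)=0$, it is trivial on $\fS$.

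Let $\tau\in R:=H^0(\fS,\cO_\fS)$ be the image of a generator of $\cL$. The ring $R$ is flat over $k[[s]]$, we have $R/sR=\cO(\Delta)$, and $\tau$ generates the ideal of $o$ in $\cO(\Delta)$. The completion of $R$ at $(s,\tau)$ is thus $k[[s,\tau]]$. The homomorphism
\[
\cO(X)\to R\to k[[s,\tau]]
\]
is a wedge whose special arc is a parametrization of $f\circ\alpha$.

In the complete local ring $k[[s,w]]$ of $\fS$ at $p_1$, the function $\tau$ is $s^cw$ times a unit. Hence $k((s))[[\tau]]=k((s))[[w]]$, and the general arc of the wedge is the image of the arc $\Spec k((s))[[w]]\to Y$ defined by $\fS\to Y$. The latter has contact orders $m_{i1}$. The special arc therefore lies in $\cB$.
\end{proof}

\section{A finite dimensional model}
\label{s:model}

The construction in this section is a variant of the one used by Drinfeld \cite{Dr} and globalized by Ng\^o \cite{Ngo}. We set it up over an affine variety $T$, which will be a point in the next section.

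Let $\cX\subset T\times\A^n\times\A^l$ be a closed subvariety, with coordinates $x$ and $y$ on the last two factors. Let $F=(F_1,\dots,F_l)$ be functions vanishing on $\cX$, and put $J=\partial F/\partial y$. Let $h$ be a multiple of $\det J$ such that $F=0$ defines $\cX$ scheme-theoretically where $h\ne0$.

For a $\C$-algebra $A$ and a monic polynomial $q\in A[t]$, let $A_q$ be the $q$-adic completion of $A[t]$. Fix $d\ge1$. A \emph{disc} over $A$ is a pair $(q,\gamma)$, where $q$ is monic of degree $d$ and $\gamma=(x,y)\colon\Spec A_q\to\cX$ is a morphism lying over an $A$-point of $T$, such that $h(\gamma)$ generates the ideal $(q)$.

Over $k$, a disc is a collection of arcs, one at each root of $q$. By Weierstrass preparation, a wedge in a fiber of $\cX$ is a disc over $k[[s]]$ if $h$ has order $d$ along its special arc. Conversely, a disc over $k[[s]]$ with $q\equiv t^d \bmod s$ is a wedge.

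\begin{lem}
\label{l:hensel}
Let $x\in A_q^n$ and $\bar y\in A_q^l$ be such that $h(x,\bar y)$ generates $(q)$. There is a disc $(q,(x,y))$ with $y\equiv\bar y \bmod q^2$ if and only if $J^{-1}F(x,\bar y)\in q^2A_q^l$. The disc is then unique. If $J^{-1}F(x,\bar y)\in q^3A_q^l$, then $y\equiv\bar y\bmod q^3$.
\end{lem}

\begin{proof}
The element $q$ is not a zero divisor, and $qJ^{-1}$ has entries in $A_q$. By Taylor's formula, the equation $F(x,\bar y+q^2w)=0$ can be written
\[
w+q\,Q(w)=-q^{-2}J^{-1}F(x,\bar y),
\]
where $Q$ is a vector of polynomials over $A_q$ without terms of degree $<2$. It has a solution if and only if the right hand side is in $A_q^l$. The solution is unique and is found by iteration, which also gives the last assertion. It lies on $\cX$ because a power of $h$ multiplies the ideal of $\cX$ into $(F)$.
\end{proof}

Call a disc \emph{polynomial} if the entries of $x$ are polynomials of degree $<4d$. By the lemma, polynomial discs are represented by a scheme $D$ of finite type over $T$. Its coordinates are the coefficients of $q$, of $x$, and of $y$ modulo $q^2$.

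The lemma also shows that in any disc we may change $x$ by a multiple of $q^4$, at the cost of changing $y$ by a uniquely determined multiple of $q^3$. Replacing $x$ by its remainder modulo $q^4$ gives a functorial retraction $\rho$ from discs to polynomial discs.

\begin{lem}
\label{l:lift}
Let $\cY$ be an open subset of the blow-up of an ideal $\fb\subset\cO(\cX)$ containing $h$. Let $(q,\gamma)$ and $(q,\gamma')$ be discs with $\gamma\equiv\gamma'\bmod q^3$. If $\gamma$ lifts to $\cY$, then so does $\gamma'$, and the lifts agree modulo $q^2$. In that case every ideal sheaf on $\cY$ containing $h$ has the same inverse image under both lifts.
\end{lem}

\begin{proof}
Let $b_i$ generate $\fb$. The inverse images of $\fb$ under $\gamma$ and $\gamma'$ contain $q$, so they are equal. Where $b_0(\gamma)$ generates this ideal, it divides $q$. There $b_0(\gamma')$ is also a generator, and $b_i(\gamma)/b_0(\gamma)\equiv b_i(\gamma')/b_0(\gamma')\bmod q^2$. The assertions follow.
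\end{proof}

\section{From wedges to trees}
\label{s:converse}

The following proposition completes the proof of Theorem~\ref{t:main}.

\begin{prop}
\label{p:converse}
If $\val_E$ is not a Nash valuation, then $E$ is swept out by a logarithmic $(-1)$-curve on every sufficiently high log model.
\end{prop}

Log models of an open subset extend to $X$, so we may assume that $X$ is affine. Choose nonzero functions $g_0,\dots,g_m$ on $X$ such that the valuation ring of $E$ is a localization of $\cO(X)[g_1/g_0,\dots,g_m/g_0]$. Choose $x,y,F,h$ as in Section~\ref{s:model}, so that $h$ is nonzero on $X$, vanishes on $Z$, and is divisible by every $g_i$.

Let $(Y^0,\Sigma^0)$ be a log model obtained by blowing up an ideal $\fb$ cosupported in $\{h=0\}$, with $\Sigma^0$ the reduced zero locus of $h$. After replacing $h$ by a power, we have $h\in\fb$. Put $d=\val_E(h)$. The form $dx_1\wedge\dots\wedge dx_n$ has no zeros outside $\Sigma^0$, and it gives
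\[
K_{Y^0}+\Sigma^0\sim\sum a_i\Sigma^0_i.
\]
We write $a_E$ for the coefficient of $E$.

Consider a disc over $k$ with $q(0)=0$, and let $t_1=0,t_2,\dots,t_r$ be the distinct roots of $q$. Its \emph{type} is the matrix $\mu=(\mu_{ij})$, where $\mu_{ij}$ is the contact order along $\Sigma^0_i$ of the arc at $t_j$. Let $D_\mu$ be the scheme of polynomial discs of type $\mu$ with labelled roots. Its $A$-points consist of elements $t_1=0,t_2,\dots,t_r\in A$ with invertible differences, and a polynomial disc that lifts to $Y^0$ and pulls back $\Sigma_i^0$ to the divisor of $\prod_j(t-t_j)^{\mu_{ij}}$. These are locally closed conditions, so $D_\mu$ is of finite type and quasi-finite over $D$. By Lemma~\ref{l:lift}, the retraction $\rho$ preserves types.

\begin{lem}
\label{l:dim}
The scheme $D_\mu$ is smooth of pure dimension $4nd-\sum_{i,j}a_i\mu_{ij}+r-1$.
\end{lem}

\begin{proof}
A disc of type $\mu$ over an Artin local ring extends to any infinitesimal thickening, as one sees in local coordinates adapted to $\Sigma^0$. Applying $\rho$ shows that $D_\mu$ is smooth.

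Consider a closed point, with arcs $\gamma_j$ on $Y^0$. A first order deformation among all discs of type $\mu$ consists of sections $\xi_j$ of $\gamma_j^*T_{Y^0}(-\log\Sigma^0)$ and displacements $c_j\in\C$ of the roots, with $c_1=0$. It changes $x$ by
\[
\big(dx(\xi_j-c_j\,d\gamma_j/dt)\big)_j\in\prod_j\C[[t-t_j]]^n=\C_q^n.
\]
The determinant of $dx$ on $\gamma_j^*T_{Y^0}(-\log\Sigma^0)$ has order $\sum_ia_i\mu_{ij}$, and $d\gamma_j/dt$ is not a logarithmic vector field. Hence these deformations map isomorphically onto a subspace $\Lambda\subset\C_q^n$ of codimension $\sum a_i\mu_{ij}-(r-1)$. By Lemmas~\ref{l:hensel} and~\ref{l:lift}, $\Lambda$ contains $q^4\C_q^n$. The tangent space of $D_\mu$ is therefore isomorphic to $\Lambda/q^4\C_q^n$, which has the stated dimension.
\end{proof}

\begin{lem}
\label{l:krull}
There is a wedge $\Phi$, given by algebraic power series, with the following properties.
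\begin{enumerate}
\item Its special arc lifts to an arc transverse to $E$ at the generic point of $E$.
\item The rational lift of $\Phi$ to $Y^0$ pulls back $\Sigma_i^0$ to $\sum_{j=1}^r\mu_{ij}B_j$, where $r\ge2$ and the $B_j$ are distinct smooth curves transverse to $\{s=0\}$.
\item Each column of $\mu$ is nonzero, $\Phi(B_1)\subset Z$, and $\sum_{i,j}a_i\mu_{ij}-a_E=r-2$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $D_Z\subset D$ be the closed set where $q(0)=0$ and $\gamma(0)\in Z$. Let $S\subset D_Z$ be the set of polynomial discs with $q=t^d$ that lift to arcs transverse to $E$ and miss the other components of $\Sigma^0$. It is the image under $\rho$ of the irreducible space of all such arcs. Its generic point $\zeta$ is the image of the generic arc of $E$, and $\dim S=4nd-a_E$.

We claim that every point $\eta\ne\zeta$ of $D_Z$ that specializes to $\zeta$ has at least two distinct roots. Realize the specialization by a disc $\gamma$ over $k[[s]]$. If there is only one root, then $h(\gamma)$ is $t^d$ times a unit. Its divisor $g_i(\gamma)$ is then $t^{\val_E(g_i)}$ times a unit. So $\gamma$ factors through the spectrum of the valuation ring of $E$, and a uniformizer pulls back to $t$ times a unit. This gives $\eta\in S$, and hence $\eta=\zeta$.

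Such points $\eta$ exist: apply $\rho$ to the wedge of Theorem~\ref{t:CSL}. Consider the subvarieties $V\subset D_Z$ that contain $\zeta$ and are closures of images of components of schemes $D_\mu$ with $r\ge2$. Choose one for which $r$ is minimal.

At every point of $V$ the polynomial $q$ has at most $r$ distinct roots. Let $\sigma_i$ be the $i$-th power sum of its roots. The Hankel determinant $\det(\sigma_{i+j})_{0\le i,j<r}$ is a regular function on $V$, and it vanishes exactly where there are fewer than $r$ distinct roots. Let $V'$ be a component of its zero locus containing $\zeta$. By the minimality of $r$, the generic point of $V'$ has a single root, and by the claim this point is $\zeta$. Krull's theorem gives $\dim V=\dim S+1$. By Lemma~\ref{l:dim}, this is the equality in (3).

Choose a $k[[s]]$-point of $V$ that joins its generic point to $\zeta$. After extracting a root of $s$, the roots $t_j$ of $q$ lie in $s\,k[[s]]$. This gives a formal wedge with properties (1)--(3), where $B_j$ has equation $\ell_j=t-t_j$.

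It remains to make the wedge algebraic. For each $j$, choose an affine open subset of $Y^0$ that contains the image of the generic point of $B_j$ and on which the $\Sigma^0_i$ are principal. Write generators of its coordinate ring, and equations of the $\Sigma^0_i$, as quotients of nonzero functions on $X$. For each of the finitely many functions $\varphi$ that occur, write $\varphi(\Phi)=\ell_j^{\,c}\,w_{\varphi,j}$ with $w_{\varphi,j}\notin(\ell_j)$. Write also $h(\Phi)=w\prod\ell_j^{d_j}$ with $w$ a unit.

Apply Artin approximation \cite[Theorem~1.10]{Ar} to these equations and to the equations of $X$, with unknowns $\Phi$, $\ell_j$, $w_{\varphi,j}$ and $w$. A close enough approximation has distinct smooth branches $\ell_j=0$ transverse to $\{s=0\}$, and the same orders of the functions $\varphi$ along them. It therefore satisfies (2) and (3). It satisfies (1) by Lemma~\ref{l:lift}.
\end{proof}

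We use weak toroidalization in the following form \cite{AK}, \cite[Theorem~1.1]{ADK}. Given a dominant morphism of complex varieties $M\to X$ and a proper closed subset of $M$, there are projective birational morphisms $M'\to M$ and $X'\to X$ from smooth varieties, with simple normal crossing boundaries, such that $M'\to X'$ is a log smooth morphism and the boundary of $M'$ contains the inverse image of the given subset.

\begin{proof}[Proof of Proposition~\ref{p:converse}]
Spread out the wedge of Lemma~\ref{l:krull}. We obtain a smooth variety $P$ with $\C(P)\subset k$, an irreducible \'etale neighborhood $M$ of $P\times\{0\}$ in $P\times\A^2$, and a morphism $\Phi\colon M\to X$. It is dominant by property (1). Toroidalize $\Phi$, putting the zero locus of $s\cdot h(\Phi)$ in the boundary.

Let $(Y,\Sigma)$ be any log model that dominates both $(Y^0,\Sigma^0)$ and $X'$ with its boundary. The fine and saturated base change of $M'\to X'$ to $Y$ is log smooth over $Y$, and is proper and birational over $M'$. After resolving it toroidally and changing notation, we have a smooth variety $M'$, proper and birational over $M$, a simple normal crossing divisor $B$ on it, and a log smooth morphism $\Psi\colon(M',B)\to(Y,\Sigma)$. In particular,
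\begin{equation}
\label{eq:logsmooth}
T_{M'}(-\log B)\to\Psi^*T_Y(-\log\Sigma)\quad\text{is surjective.}
\end{equation}

The geometric generic fiber $M'_k$ of $M'\to P$ is a smooth surface with simple normal crossing boundary, and the divisor of $s$ is supported on the boundary. Along this divisor, the map $M'\to P\times\A^1$ defined by $s$ is therefore log smooth. Its relative log tangent sheaf $\cT'$ is a subbundle of $T_{M'}(-\log B)|_{M'_k}$ with trivial quotient. By \eqref{eq:logsmooth}, the cokernel of $\cT'\to\Psi^*T_Y(-\log\Sigma)$ is a quotient of a trivial bundle.

Extract a sufficiently divisible root of $s$ and normalize. Over a small neighborhood of the origin of $M_k$, the special fiber becomes a log curve $\Delta\cup C$. Here $\Delta$ is the proper transform of $\{s=0\}$, and $C$ is the fiber over the origin. The latter is a curve, since the $B_j$ have been separated. It is connected of arithmetic genus zero, since it is contracted to a smooth point of a surface. The marked points are cut out by the horizontal components of the boundary.

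The morphism $\Psi$ restricts to a morphism $g\colon C^\dagger\to Y^\dagger$. Relative log tangent sheaves commute with the base change just made, so $\cN_g$ is globally generated. Forget the marked points at which all contact orders vanish. This replaces $\cN_g$ by a quotient. Among the remaining marked points are the $r$ points given by the $B_j$, and we let $r'$ be the number of the others. The valuation given by $B_1$ has center in $Z$. It differs from $\val_E$, because its value on $h$ is less than $d$. Together with property (1), this shows that $g$ is a free log tree sweeping out $E$.

To compute the index, let $\nu\colon Y\to Y^0$ be the given morphism, and write
\[
K_Y+\Sigma=\nu^*(K_{Y^0}+\Sigma^0)+H.
\]
The divisor $H$ is effective, is supported on $\Sigma$, and does not contain $E$. It contains every component of $\Sigma$ that is not in $\nu^{-1}(\Sigma^0)$. Each of the $r'$ additional marked points has positive contact with one of these components, so $H\cdot C\ge r'$ by \eqref{eq:degree}. The same formula gives
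\[
\nu^*(K_{Y^0}+\Sigma^0)\cdot C=\sum_{i,j}a_i\mu_{ij}-a_E=r-2.
\]
Hence $\ind(g)\le-(r-2)-r'+(r+r'-1)=1$, and Lemma~\ref{l:positive} shows that $\ind(g)=1$.
\end{proof}

\begin{rmk}
Suppose that $f$ factors through a normal $\Q$-Gorenstein variety $X'$ that is proper and birational over $X$. Let $A$ denote the log discrepancy over $X'$, and put $\kappa=A-1$. Then \eqref{eq:degree} gives
\[
\ind(g)=-K_{X'}\cdot C+\kappa(\val_E)-\sum_j\kappa(u_j).
\]
If $X'=X$, a logarithmic $(-1)$-curve yields the relation
\[
\kappa(\val_E)=1+\sum_j\kappa(u_j).
\]
This is the formula for the discrepancy of the blow-up of a codimension two center, and it holds for every divisor missed by the Nash map, essential or not. If instead $X'$ is terminal, $K_{X'}$ is nef over $X$, and $E$ is a divisor on $X'$, then every log tree has index $\le0$. Theorem~\ref{t:main} thus recovers the theorem of \cite{dFD}, and with it that of \cite{FP}.
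\end{rmk}

\section{The Nash problem in families}
\label{s:families}

\begin{proof}[Proof of Theorem~\ref{t:open}]
Suppose that $\val_{E_0}$ is a Nash valuation for some point $0\in T$. After shrinking around the generic point of $E_0$ and its images, we may assume that $T$, $\cX$ and $\cY$ are affine, that $\cE$ has an equation $z$, and that
\[
\cO(\cY)=\cO(\cX)[b_1/b_0,\dots,b_m/b_0]
\]
with $b_0$ nonzero on $X_0$. The morphism $\cX\to T$ is smooth at the generic point of $X_0$. We can thus choose $x,y,F,h$ as in Section~\ref{s:model}, so that $h$ is nonzero on $X_0$, vanishes on $\cZ$, and is divisible by $b_0$. Put $d=\val_{E_0}(h)$.

Let $W\subset D$ be the closed set where $q(0)=0$ and $\gamma(0)\in\cZ$. Call a disc \emph{transverse} if $q(0)=0$ and it lifts to $\cY$ with $z$ pulling back to a generator of $(t)$. By Lemma~\ref{l:lift}, a disc is transverse if and only if its image under $\rho$ is. The transverse polynomial discs form a locally closed subscheme $S\subset D$, supported in $W$. Indeed, $b_0(\gamma)$ divides $q$, so $A_q/(b_0(\gamma))$ is a finite locally free $A$-module, and the vanishing of the $b_i(\gamma)$ in it is a closed condition.

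Since $\cY$ and $\cE$ are smooth over $T$, a transverse disc over an Artin local ring extends over any infinitesimal thickening mapping to $T$. The new polynomial $q$ is given by Weierstrass preparation. Applying $\rho$, we see that $S$ is smooth over $T$.

Call an arc on $Y_\lambda$ that is transverse to $E_\lambda$ \emph{movable} if, after a field extension, its image is the special arc of a wedge on $X_\lambda$ that maps $\{t=0\}$ into $Z_\lambda$ and has no lift to $Y_\lambda$ under which $z$ generates $(t)$. If $\val_{E_\lambda}$ is not Nash, then the generic arc of $E_\lambda$ is movable, by Theorem~\ref{t:CSL}. If it is Nash, then the generic arc is not movable. Indeed, the general arc of such a wedge would again be the generic point of $\cA_{E_\lambda}$. Every nonzero function $\varphi$ would then pull back to $t^{\val_{E_\lambda}(\varphi)}$ times a unit, and the lift would exist.

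Let $N_\lambda$ be the closure of $W_\lambda\smallsetminus S_\lambda$, and let $(q,\gamma)$ be a transverse disc over $k$ lying over $\lambda$. We need two observations.

\smallskip
(i) \emph{If the arc of $\gamma$ at $t=0$ is movable, then $\rho(q,\gamma)\in N_\lambda$.} Deform this arc by the given wedge, keep the arcs at the other roots constant, and apply $\rho$. We get a $k[[s]]$-point of $W_\lambda$ that does not factor through $S$. Its closed point is in $S$ and $S$ is locally closed, so its generic point is not in $S$.

\smallskip
(ii) \emph{If $q=t^d$ and $\rho(q,\gamma)\in N_\lambda$, then $\gamma$ is movable.} After enlarging $k$, there is a $k[[s]]$-point $(q_s,\gamma_s)$ of $W_\lambda$ with special fiber $\rho(q,\gamma)$ that is not transverse. The $x$-coordinates of $\gamma$ and of $\rho(q,\gamma)$ differ by $t^{4d}\xi(t)$ for some $\xi\in k[[t]]^n$. Add $q_s^4\,\xi(t)$ to the $x$-coordinates of $\gamma_s$ and apply Lemma~\ref{l:hensel}. The resulting wedge has special arc $\gamma$ and maps $\{t=0\}$ into $Z_\lambda$. By Lemma~\ref{l:lift}, it is not transverse.

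\smallskip
Let $\zeta\in S_0$ be the image under $\rho$ of the generic arc of $E_0$. By (ii), the sets $W_0$ and $S_0$ agree near $\zeta$. Let $e$ be their dimension there. By Chevalley's semicontinuity theorem, $\zeta$ has an open neighborhood $U\subset W$ whose fibers over $T$ have dimension at most $e$. We may assume that $S\cap U$ is smooth of relative dimension $e$. Its image in $T$ is an open neighborhood of $0$.

Let $\lambda$ lie in this neighborhood. Then $S_\lambda\cap U$ is dense in some component of $W_\lambda$, so there is a closed point $(q,\gamma)$ of $S_\lambda$ outside $N_\lambda$. Choose \'etale coordinates $z,w_2,\dots,w_n$ on $Y_\lambda$ at $\gamma(0)$. Deform the arc at $t=0$ by adding $st\,\xi_1(t)$ to $z$ and $s\,\xi_i(t)$ to $w_i$, where the coefficients of the series $\xi_i$ are algebraically independent. Keep the other arcs constant.

The generic fiber of this deformation is a transverse disc whose arc at $t=0$ is the generic arc of $E_\lambda$. Its image under $\rho$ specializes to $(q,\gamma)$, so it is not in $N_\lambda$. By (i), the generic arc of $E_\lambda$ is not movable. Therefore $\val_{E_\lambda}$ is a Nash valuation.
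\end{proof}

\section{The examples of Ishii--Koll\'ar and de Fernex}

The four-dimensional counter-example in \cite{IK} has for $E$ a smooth cubic threefold. A general line on it has trivial normal bundle, and is a logarithmic $(-1)$-curve by Example~\ref{eg:line}. Six such lines pass through a general point of $E$. They are enough to exclude $\val_E$ from the image of the Nash map, although $E$ is not birationally ruled and hence is essential.

In the first example of \cite{dF}, the divisor $E$ is a smooth quadric surface, and the general lines of either ruling are logarithmic $(-1)$-curves. The second example is the member $\lambda=0$ of the family
\[
(\lambda x_1^2+x_2^2+x_3^2)x_4+x_1^3+x_2^3+x_3^3+x_4^5+x_4^6=0,
\]
whose general member behaves like the first. The quadrics $E_\lambda$ degenerate to a cone $E_0$. After removing the vertex of the cone, Theorem~\ref{t:open} applies and shows that $\val_{E_0}$ is not a Nash valuation, without any computation of jet schemes.

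This example also shows why the smooth wedges of \cite[Lemma~4.2]{IK} cannot account for every case. The divisor $E_0$ is extracted from a point, on the blow-up of the hypersurface, that is formally isomorphic to $xy=z^2+w^3$. This singularity is factorial, so it contains no smooth formal surface. It does carry the wedge
\[
x=t,\qquad z=s^3+at,\qquad w=-s^2+bt,\qquad y=(z^2+w^3)/t,
\]
a sideways deformation in the sense of \cite{JK}. For generic $a$ and $b$, its special arc is transverse to $E_0$ at the generic point. Its differential at the origin has rank one, and lifting it to the blow-up of the singular point takes more than one blow-up of the $(s,t)$-plane. Log trees are designed to record wedges of this kind.

\end{document}
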